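\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}[1]{\mathbf{CP}^{#1}}
\newcommand{\Sym}[1]{\mathcal{S}_{#1}}
\newcommand{\Alt}[1]{\mathcal{A}_{#1}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\kk}{\Bbbk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Solving equations by holomorphic iteration takes many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen proved that no rational iteration on the Riemann sphere reliably finds a root of a polynomial of degree four or more. Crass's critically finite maps with $\Sym{n}$ symmetry escape this obstruction by acting on $\CP{n-2}$. We show that the dimension has to grow in this way. For $n\geq 8$, a generally convergent algorithm for degree $n$ that iterates holomorphic maps of $\CP{k}$ requires $k$ to exceed the essential dimension of $\Sym{n}$. In particular $k>n/2$, and no fixed dimension serves all degrees. The reason is dynamical: an algebraic family of maps of $\CP{k}$ with at least $k$ moduli has attracting cycles of arbitrarily large period, unless its generic members are Latt\`es maps or have a totally invariant superattracting linear subspace.
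\end{abstract}
\maketitle

\section{Overview}

A purely iterative algorithm attaches a map to each polynomial, rationally in the coefficients, and reads off a solution from the limit of an orbit. It is \emph{generally convergent} if this works for almost every polynomial and starting point. Answering a question of Smale, McMullen \cite{Mc} showed that on $\CP{1}$ there is no such root-finder in degree four or more. (There is one if complex conjugation is allowed \cite{SS}.) Doyle and McMullen \cite{DM} solved the quintic with a tower of algorithms and proved that one-variable towers go no further.

The natural response is to add variables. Crass attacked the sextic on $\CP{2}$ \cite{sextic}, and in \cite{Cr} he found for each $n$ a critically finite holomorphic map of $\CP{n-2}$ with $\Sym{n}$ symmetry. His conjecture on its Fatou set was proved by Ueno \cite{U}, and Sun and Zhao have now described the Fatou set of every critically finite map \cite{SZ2}. So holomorphic iteration in $n-2$ variables reliably breaks the symmetry of an equation of degree $n$. Whether so many variables are needed is a different matter. Particular methods in several variables are known to fail \cite{RSS}, but we know of no earlier result that excludes all holomorphic algorithms in any dimension $k\geq2$.

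This paper proves McMullen's impossibility theorem in every dimension. For $n\geq 8$, the least dimension $k$ of a generally convergent holomorphic algorithm satisfies
$$\frac n2<\ed(\Sym{n})+1\leq k\leq n-2,$$
where $\ed$ is essential dimension (Theorem~\ref{thm:bound}). No symmetry, hyperbolicity, or critical finiteness is assumed.

In one variable, a multiplier that varies algebraically takes small values somewhere and so creates an unwanted attractor. In $k$ variables, all $k$ multipliers of one cycle must be small at the same time. A theorem saying only that some multiplier varies does not suffice. Theorem~\ref{thm:cycles} supplies a cycle whose multipliers can be scaled together.

The argument has three parts:
\begin{enumerate}
\item an algebraic group, the \emph{hull}, records how the derivatives of the iterates depend on the parameter, and it contains a dilation for each modulus (Section~\ref{sec:hull});
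\item homoclinic orbits transfer these dilations to the multipliers of a cycle (Section~\ref{sec:cycles});
\item a generally convergent family therefore has few moduli, and Galois theory bounds $n$ (Section~\ref{sec:bound}).
\end{enumerate}
The hull is Zimmer's algebraic hull \cite{Z} in a rational setting, or a truncation of Malgrange's groupoid \cite{Ma}, which Casale computed for maps of $\CP{1}$ \cite{Ca}. Ji and Xie used homoclinic cycles to study multipliers in one variable \cite{JX}. For multipliers on the full space of maps of $\CP{k}$, see \cite{GTV}. The last section treats low dimensions, and an appendix contains the proofs of three technical lemmas.

\section{Families, algorithms, and traps}

Throughout, a \emph{map} of $\CP{k}$ is holomorphic and has degree $d\geq2$.

\subsection{Families}

A \emph{family} is a morphism $\Lambda\times\CP{k}\to\CP{k}$, $(\lambda,x)\mapsto f_\lambda(x)$, where $\Lambda$ is a smooth irreducible quasi-projective variety and each $f_\lambda$ is a map. Maps have finite automorphism groups, and their conjugacy classes form a moduli space \cite{Le}. The \emph{number of moduli} of the family is the dimension of the image of $\Lambda$ in that space. Call $v\in T_\lambda\Lambda$ \emph{trivial} if
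\begin{equation}\label{eq:trivial}
\partial_vf=\xi\circ f_\lambda-Df_\lambda\,\xi
\end{equation}
for a holomorphic vector field $\xi$ on $\CP{k}$, that is, if $v$ is tangent to the conjugacy class.

Fix a countable algebraically closed field $\kk\subset\C$ over which all the data are defined. A parameter $\lambda_0$ is \emph{generic} if it lies on no proper subvariety defined over $\kk$, and no nonconstant function algebraic over $\kk(\Lambda)$ has a value of modulus one at $\lambda_0$. The other parameters form a meager set of measure zero. At a generic parameter, the codimension of the space of trivial vectors is the number of moduli. Also, functions algebraic over $\kk(\Lambda)$ are holomorphic there, and the rank of their differentials equals their transcendence degree over $\kk$.

\subsection{Algorithms}

Let $n\geq5$. Fix a finite set of \emph{targets}: polynomials in the roots $r_1,\dots,r_n$, none of them invariant under the alternating group $\Alt{n}$. For a root-finder the only target is $r_1$.

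An \emph{algorithm for degree $n$ in dimension $k$} consists of a family of maps of $\CP{k}$, parametrized by a Zariski open set $\Lambda$ of monic polynomials of degree $n$, and a rational function $R$ on $\Lambda\times\CP{k}$. A pair $(\lambda,x)$ \emph{succeeds} if the $f_\lambda$-orbit of $x$ converges to a point $z$, the function $R$ is regular at $(\lambda,z)$, and $R(\lambda,z)$ is the value of a target at some ordering of the roots of $\lambda$. The algorithm is \emph{generally convergent} if the set of successful pairs contains an open dense set or has full measure. The limit $z$ need not be attracting.

Two examples live in the algebra $\C[X]/(\lambda)$, which evaluation at the roots identifies with $\C^n$. Squaring, with $R=\tr(Xx)/\tr(x)$, is a generally convergent root-finder in dimension $n-1$. Crass's map commutes with $\Sym{n}$, so it defines a family on the projectivized elements of trace zero. By \cite{Cr,U}, an open dense set of orbits converges to points whose coordinates take just two values. With $R=\tr(Xx)^2/\tr(x^2)$, this is a generally convergent algorithm in dimension $n-2$.

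\subsection{Background on a single map}

Let $\mu$ be the equilibrium measure of a map $f$, let $J$ be its support, and let $P_f$ be the union of the critical values of all the iterates. A set $Z$ is \emph{totally invariant} if $f^{-1}(Z)=Z$. For an algebraic set the inclusion $f^{-1}(Z)\subset Z$ suffices, and then each component is totally invariant under an iterate. We use the following facts; see \cite{BD1,BD2,DS}.
\begin{enumerate}
\item[(F1)] The measure $\mu$ does not charge proper analytic subsets of balls. The set $J$ is totally invariant, and its repelling periodic points are dense in it.
\item[(F2)] There is a largest totally invariant proper algebraic set $\EE$. It consists of critical values. For $y\notin\EE$, the $d^{km}$ preimages of $y$ under $f^m$ equidistribute to $\mu$.
\item[(F3)] For each $\epsilon>0$ there is an $l$ with this property. If a closed topological disk in a line avoids the critical values of $f^l$, then for large $m$ it has at least $(1-\epsilon)d^{km}$ lifts under $f^m$ that avoid the critical points of $f^m$ and have diameter $O(d^{-m/2})$.
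\end{enumerate}

A \emph{Latt\`es map} is the quotient, by a finite group of isometries, of an affine map of a complex torus whose linear part is $\sqrt d$ times a unitary map. Berteloot and Dupont proved that $f$ is Latt\`es if $\mu$ is absolutely continuous \cite{BeD}. Under a Latt\`es map, small balls about a fixed point grow exponentially. Thus every fixed point has a multiplier of modulus greater than one.

\subsection{Traps}

A \emph{trap} for $f$ is a nonempty proper linear subspace $L$ such that, for some $r\geq1$,
$$f^{-r}(L)=L\qquad\text{and}\qquad Df^r(T_x\CP{k})\subset TL\quad\text{for all }x\in L.$$
Under $f^r$, a trap attracts a neighborhood of itself. A nonempty intersection of traps is a trap, and so is a trap of $f^r|_L$.

\begin{lemma}\label{lm:linear}
A totally invariant irreducible subvariety of $\CP{k}$ is linear. If $L_1,\dots,L_c$ are disjoint subvarieties of this kind, then $\sum(\dim L_i+1)\leq k+1$.
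\end{lemma}

The first assertion is the well-known linearity conjecture; see \cite{MY} for recent work on totally invariant sets. It is only a tool here, and we claim no priority for it. The appendix proves it, along with the next lemma.

\begin{lemma}\label{lm:notrap}
Suppose that $f$ has no trap.
\begin{enumerate}
\item[(a)] No hypersurface $D$ satisfies $f^{-1}(D)\subset D$.
\item[(b)] The map $f$ preserves no rational distribution $\mathcal F\subset T\CP{k}$ of rank strictly between $0$ and $k$.
\item[(c)] If $f$ preserves a rational connection on the canonical bundle, then $f$ is Latt\`es.
\end{enumerate}
\end{lemma}

\section{The hull of a family}\label{sec:hull}

In this section $\lambda_0$ is a generic parameter of a family, and $f=f_{\lambda_0}$ has no trap and is not Latt\`es. Let $T=T_{\lambda_0}\Lambda$ and $V=\C^k$. Use a local coordinate $t\in T$ on $\Lambda$ centered at $\lambda_0$.

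\subsection{Frames}

A \emph{frame} at $y$ is a germ $\phi_t(x):(T\times V,0)\to(\CP{k},y)$, with $\phi_0$ locally biholomorphic, taken modulo the ideal $(t)^2+(t,x)^3$. Such jets with values in $(V,0)$ form a linear algebraic group $\Gamma$ under composition in $x$. Its elements are
$$\gamma_t(x)=Ax+b(t)+Q(x,x)+M(t)x,$$
where $A\in\mathrm{GL}(V)$, $b\in T^*\otimes V$, $Q\in S^2V^*\otimes V$, and $M\in T^*\otimes\mathrm{End}\,V$. The frames form a principal $\Gamma$-bundle $\PP$ over $\CP{k}$. Away from the critical set, $f$ lifts to
$$F:\phi_t\mapsto f_t\circ\phi_t,$$
which commutes with $\Gamma$.

An \emph{invariant reduction} to an algebraic subgroup $\GG\subset\Gamma$ is an algebraic principal $\GG$-subbundle $\QQ\subset\PP$, over a nonempty Zariski open set $W$, such that $F(\QQ_y)=\QQ_{f(y)}$ for general $y$. By continuity, $F^m(\QQ_y)=\QQ_{f^m(y)}$ whenever $y$ and $f^m(y)$ lie in $W$ and $Df^m(y)$ is invertible.

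Fix an invariant reduction with $\GG$ minimal, and call $\GG$ the \emph{hull}. Let $H\subset\mathrm{GL}(V)$ be the group of its linear parts $A$, with identity component $H^0$. Shrink $W$ so that it lies in an affine chart and avoids the critical values of $f^l$, where $l$ comes from (F3) with $\epsilon=1/2$.

\begin{lemma}\label{lm:constant}
An $F$-invariant, $\GG$-equivariant rational map from $\QQ$ to a $\GG$-variety is constant.
\end{lemma}

\begin{proof}
Let $Y$ be the closure of the image. The group $\GG$ permutes its components transitively. A $\GG$-invariant rational function on $Y$ induces an $f$-invariant rational function on $\CP{k}$. This is constant, since $f^*$ multiplies the degree of its polar divisor by $d$. By Rosenlicht's theorem, $Y$ has a dense orbit. The fiber over a point of that orbit is an invariant reduction to the stabilizer of the point. By minimality the stabilizer is $\GG$, and so $Y$ is a point.
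\end{proof}

\subsection{Dilations in the hull}

\begin{prop}\label{prop:dilate}
The group $H$ is reductive. After translating $\QQ$ by an element of $\Gamma$, we have $H\subset\GG$. For each nontrivial $v\in T$, the hull then contains a dilation
$$x\mapsto(1+a(t))\,x\qquad\text{with }a\in T^*,\ a(v)\neq0.$$
\end{prop}

\begin{proof}
An $H$-invariant subspace of $V$ defines an $f$-invariant distribution. By Lemma~\ref{lm:notrap}(b), $H$ acts irreducibly, and so it is reductive. Mostow's theorem on Levi subgroups allows us to conjugate $\GG$ in $\Gamma$ so that
$$\GG=H\ltimes\exp\mathfrak u.$$
Here $\mathfrak u$ is an $H$-invariant Lie algebra of jets of vector fields $b(t)+Q(x,x)+M(t)x$.

Next, $H$ contains the scalars. Indeed, a repelling periodic point in $W$ gives an element of $H$ with $|\det|>1$. Hence $\det$ is nontrivial on some central one-parameter subgroup of $H^0$. The product of its conjugates under $H/H^0$ is a nontrivial one-parameter subgroup that is central in $H$. By Schur's lemma it consists of scalars.

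The scalars act on $b$, $Q$, and $M$ with three different weights. Therefore $\mathfrak u=\mathfrak b\oplus\mathfrak q\oplus\mathfrak m$ splits according to these three types. By irreducibility, $\mathfrak b=T'\otimes V$ for a subspace $T'\subset T^*$.

Suppose that $T'$ annihilates $v$. Then the vector $\xi(y)=\partial_v\phi(0,0)$ is the same for all $\phi\in\QQ_y$. It defines a rational vector field, and the invariance of $\QQ$ gives (\ref{eq:trivial}). By that equation, if $\xi$ is holomorphic near $y$, then it is holomorphic near $f(y)$. Its polar divisor thus contains its own preimage, and is empty by Lemma~\ref{lm:notrap}(a). So $v$ is trivial. For nontrivial $v$ we can accordingly choose $a\in T'$ with $a(v)\neq0$.

Suppose that $\tr Q(w,\cdot)=0$ for all $Q\in\mathfrak q$ and $w\in V$. Then $\det D\gamma_0$ has zero differential at the origin for every $\gamma\in\GG$. So all frames in $\QQ_y$ carry the standard volume form of $V$ to the same $1$-jet, up to a constant factor. This defines an $f$-invariant rational connection on the canonical bundle, contrary to Lemma~\ref{lm:notrap}(c).

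Hence there are $Q\in\mathfrak q$ and $w\in V$ with $\tr Q(w,\cdot)\neq0$. The bracket of $Q$ with $a\otimes w\in\mathfrak b$ shows that $a\otimes Q(w,\cdot)\in\mathfrak m$. As an $H$-submodule, $\mathfrak m$ is preserved by projection onto the $H$-invariants. By Schur's lemma, this projection on $\mathrm{End}\,V$ is $M\mapsto(\tr M/k)\,\mathrm{id}$. Thus $a\otimes\mathrm{id}\in\mathfrak m$, and its exponential is the required dilation.
\end{proof}

\subsection{Backward orbits fill the hull}

Over the affine chart, write frames as pairs $(y,\gamma)\in\C^k\times\Gamma$. Then $F(y,\gamma)=(f(y),\theta(y)\gamma)$ for a rational map $\theta$ to $\Gamma$. Let $U$ be a ball in the chart. Call a function $\Phi$ on $\PP|_U$ \emph{admissible} if $y\mapsto\Phi(y,\cdot)$ is a holomorphic map from $U$ to a finite-dimensional space $\Pi$ of regular functions on $\Gamma$. The dependence on $y$ is allowed to be transcendental.

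\begin{prop}\label{prop:dense}
Let $p\in W\cap J$ be periodic, let $\phi^p\in\QQ_p$, and let $\BB$ be the set of frames sent to $\phi^p$ by some iterate of $F$. Let $U$ be a ball about $p$. An admissible function on $\PP|_U$ that vanishes on $\BB$ vanishes on $\QQ$.
\end{prop}

\begin{proof}
Let $\Phi$ be the function. Enlarge $\Pi$ so that it is invariant under left translation by $\Gamma$.

\emph{Step 1: the projection $\Sigma$ of $\BB$ is dense in $J$.} The set $\Sigma\subset J$ consists of the noncritical preimages of $p$ under the iterates. By (F2), (F3), and the choice of $W$, we have $\mu(\overline\Sigma)\geq1/2$. So $\overline\Sigma$ contains a point outside $P_f$. It contains all the iterated preimages of that point as well, and these are dense in $J$. By (F1), near no point of $J$ does $\Sigma$ lie in a proper analytic set.

\emph{Step 2: local relations.} For $y\in J$, let $I_y$ consist of the germs at $y$ of meromorphic maps $\psi$ to $\Pi$ such that $\psi(x)(\gamma)=0$ whenever $(x,\gamma)\in\BB$ and $x$ is near $y$ and outside some proper analytic set. This is a vector space over the field of meromorphic germs. Choose $y_0\in J$ where its dimension is largest. A basis is defined on a ball $U_0$ about $y_0$, and by maximality it is a basis of $I_y$ for every $y\in U_0\cap J$. Its span is a meromorphic map $I$ from $U_0$ to a Grassmannian of $\Pi$.

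If $Df^m(x)$ is invertible, then $F^m$ transports germs of such maps from $x$ to $f^m(x)$. When $x\in J$, it carries $I_x$ onto $I_{f^m(x)}$. The reason is that $F^m$ matches the frames of $\BB$ near these two points, apart from those over a finite set.

\emph{Step 3: the map $I$ is rational.} Fix $z\in(U_0\cap J)\setminus P_f$ and a smaller ball $U_1$ about $y_0$. Given $y\notin P_f$, join $z$ to $y$ by an arc that lies in a line and avoids $P_f$. This is possible because the line meets $P_f$ in a countable set. If $y\in U_0$, take the arc in $U_0$. Say that $x\in f^{-m}(y)$ is \emph{good for $y$} if the lift of the arc that ends at $x$ lies in $U_0$. By (F3), all but $o(d^{km})$ points of $f^{-m}(y)\cap U_1$ are good. By (F2), this set contains a positive proportion of $f^{-m}(y)$.

The lift that ends at a good point starts in $U_0\cap J$. By Step~2, transporting $I$ from this lift gives a meromorphic continuation of the germ of $I$ at $z$ along the arc. So all good points, for all $m$, give the same germ $\bar I_y$ at $y$. If $y\in U_0$, it is the germ of $I$.

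Now take any $x\in U_0$ with $y=f^r(x)\notin P_f$. Then $x\notin P_f$. By the count above, for large $m$ some point of $f^{-m}(x)\cap U_1$ is good for both $x$ and $y$. Hence the transport of $I$ from $x$ to $y$ is $\bar I_y$.

Thus all transports of $I$ agree over the complement of $P_f$, which is dense. Since the iterates are branched coverings, the transports descend to a single meromorphic map $\bar I$ on $\bigcup_r f^r(U_0)$. By (F2) this open set contains the complement of $\EE$, and $\EE$ contains no hypersurface by Lemma~\ref{lm:notrap}(a). So $\bar I$ extends to a rational map on $\CP{k}$. It is invariant under transport, and its germ at each $y\in J\setminus P_f$ corresponds to $I_y$.

\emph{Step 4: conclusion.} The map
$$(y,\gamma)\mapsto\{\psi(\gamma\,\cdot):\psi\in\bar I(y)\}\subset\Pi$$
is $F$-invariant and $\GG$-equivariant. By Lemma~\ref{lm:constant}, it has a constant value $\Pi'$ on $\QQ$. Over $W$ the set $\BB$ lies in $\QQ$. Evaluating at a frame of $\BB$ over a general point of $\Sigma\cap U_0$ shows that all functions in $\Pi'$ vanish at the identity. Therefore $\bar I(y)$ vanishes on $\QQ_y$ for general $y$.

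Finally, the germ of $\Phi$ at a point $y\in(U\cap J)\setminus P_f$ belongs to $I_y$. By the identity theorem, $\Phi(y,\cdot)\in\bar I(y)$ for general $y\in U$. By continuity, $\Phi$ vanishes on $\QQ$ over all of $U\cap W$.
\end{proof}

\section{Moduli produce attracting cycles}\label{sec:cycles}

\begin{thm}\label{thm:cycles}
Suppose that a family of maps of $\CP{k}$, $k\geq1$, has at least $k$ moduli. Suppose also that at some generic parameter the map has no trap and is not Latt\`es. Then the family contains maps with attracting cycles of arbitrarily large period.
\end{thm}

The idea is to choose a cycle whose multipliers vary as much as possible. Nearby homoclinic cycles cannot vary more, which imposes linear relations on their first variations. Proposition~\ref{prop:dense} extends the relations to the hull, where we test them on a dilation.

\begin{proof}
Keep the notation of Section~\ref{sec:hull}, with $\QQ$ translated as in Proposition~\ref{prop:dilate}.

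\emph{The choice of a cycle.} A repelling periodic point of $f$ moves holomorphically with $t$, and its multipliers are algebraic over $\kk(\Lambda)$. Define its \emph{rank} to be their transcendence degree. Let $\rho\leq k$ be the largest number such that the repelling periodic points of rank $\rho$ in $J$ are Zariski dense. It exists by (F1). Choose such a point $p\in W$ outside the Zariski closure of those of higher rank. Its period can be taken as large as we please.

Fix $\phi^p\in\QQ_p$ and use it to identify $T_p\CP{k}$ with $V$. The derivative of the return map at $p$ lies in $H$. Choose a multiple $s$ of the period with $Df^s(p)\in H^0$. Let $p(t)$ be the continuation of $p$, and let $h_t$ be the local inverse of $f_t^s$ that fixes $p(t)$. For small $t$, and in a suitable norm, $h_t$ uniformly contracts a ball $U\subset W$ about $p$ into itself.

Let $\alpha_1(t),\dots,\alpha_k(t)$ be the eigenvalues of $Dh_t(p(t))$, in order of decreasing modulus at $t=0$. Put $\beta_j=\alpha_1\cdots\alpha_j$. The linear map
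$$\Delta=(d\log\beta_1,\dots,d\log\beta_k)\big|_{t=0}:T\to\C^k$$
has rank $\rho$. We claim that
\begin{equation}\label{eq:claim}
(1,2,\dots,k)\in\Delta(T).
\end{equation}
This is clear if $\rho=k$, so assume $\rho<k$. The trivial vectors have codimension at least $k$. Hence there is a nontrivial $v\in\ker\Delta$.

\emph{Homoclinic cycles.} By Lemma~\ref{lm:limit} below, along a sequence $N\to\infty$ there are limits
$$M_j(t,y)=\lim N^{-e_j}\beta_j(t)^{-N}\,{\textstyle\bigwedge^j}Dh_t^N(y),\qquad M_j(0,p)\neq0.$$
Suppose that $x\in U$, $f^m(x)=p$, and $Df^m(x)$ is invertible. Let $g_t$ be the local inverse of $f_t^m$ with $g_0(p)=x$. For large $N$ and small $t$, the map $h_t^N\circ g_t$ has an attracting fixed point $q_N(t)$, and $q_N(t)\to p(t)$ uniformly. The point $q_N(0)$ is a repelling periodic point of $f$. It lies in $J$, being a limit of preimages of $p$. By the choice of $p$, its rank is at most $\rho$ for large $N$.

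Let $\sigma_{j,N}(t)=\tr\bigwedge^jD(h_t^N\circ g_t)(q_N(t))$. Uniformly for small $t$,
\begin{equation}\label{eq:cj}
\frac{\sigma_{j,N}(t)}{N^{e_j}\beta_j(t)^N}\longrightarrow
c_j(t):=\tr\Bigl[M_j\bigl(t,g_t(p(t))\bigr)\,{\textstyle\bigwedge^j}Dg_t(p(t))\Bigr].
\end{equation}
Assume that every $c_j(0)$ is nonzero. Then at $t=0$,
$$(d\log\sigma_{j,N})_j=N\Delta+(d\log c_j)_j+o(1),$$
and the left side has rank at most $\rho$. Choose $w_1,\dots,w_\rho\in T$ whose images form a basis of $\Delta(T)$. The values of the left side on $w_1/N,\dots,w_\rho/N,v$ are linearly dependent. Passing to the limit gives
\begin{equation}\label{eq:relation}
(\partial_v\log c_1,\dots,\partial_v\log c_k)\in\Delta(T).
\end{equation}

\emph{Passing to the hull.} Formula (\ref{eq:cj}) defines $c_j$ modulo $(t)^2$ for an arbitrary frame $\phi$ over $U$, if we put $g_t=\phi_t\circ(\phi_t^p)^{-1}$. Let $(b_1,\dots,b_k)$ be a linear form on $\C^k$ that annihilates $\Delta(T)$, and set
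$$\Phi(\phi)=(c_1\cdots c_k)^2\,\sum_j b_j\,\partial_v\log c_j\,\Big|_{t=0}.$$
This is an admissible function, and it vanishes when some $c_j(0)$ does. The frames of $\BB$ over $U$ are the $g_t\circ\phi_t^p$ with $g_t$ as in the preceding step. By (\ref{eq:relation}), $\Phi$ vanishes on them. By Proposition~\ref{prop:dense}, $\Phi$ vanishes on $\QQ_p$.

For $S\in H^0$, the frame $\phi^pS$ lies in $\QQ_p$ and has
$$c_j(0)=\tr\bigl[M_j(0,p)\,{\textstyle\bigwedge^j}S\bigr].$$
The linear span of $\bigwedge^jH^0$ is a semisimple algebra, because $H^0$ is reductive. So its trace form is nondegenerate. This algebra contains $M_j(0,p)\neq0$, which is a limit of multiples of powers of $\bigwedge^jDf^s(p)^{-1}$. Hence no $c_j(0)$ vanishes identically in $S$. Since $H^0$ is an irreducible variety, some $S$ makes all of them nonzero.

Compose this frame with the dilation of Proposition~\ref{prop:dilate}. The result is again in $\QQ_p$. Modulo $(t)^2$, the point $g_t(p(t))$ is unchanged and $Dg_t(p(t))$ is multiplied by $1+a(t)$. So $c_j(0)$ is unchanged and $\partial_v\log c_j$ increases by $j\,a(v)$. As $\Phi$ vanishes at both frames and $a(v)\neq0$, we get $\sum jb_j=0$. This proves (\ref{eq:claim}).

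\emph{Making the cycle attract.} By (\ref{eq:claim}), some $w\in T$ has $\partial_w\log\alpha_i=1$ for every $i$. Choose an irreducible variety $\widetilde\Lambda$, defined over $\kk$ and generically finite over $\Lambda$, on which $p(t)$ and the $1/\alpha_i$ are regular and the exact period of $p(t)$ is constant. Let $Y\subset\C^k$ be the closure of the image of $(1/\alpha_1,\dots,1/\alpha_k)$. The radial vector field is tangent to $Y$ at the point given by $t=0$. That point lies on no proper subvariety of $Y$ defined over $\kk$, so the field is tangent to $Y$ everywhere. Thus $Y$ is a cone and contains $0$. The image of $\widetilde\Lambda$ is dense in $Y$ and so meets the open unit polydisk. At a corresponding parameter, the cycle is attracting.
\end{proof}

\begin{lemma}\label{lm:limit}
There are integers $e_j\geq0$ and a sequence $N\to\infty$ along which each
$N^{-e_j}\beta_j(t)^{-N}\bigwedge^jDh_t^N(y)$
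converges, locally uniformly for small $t$ and $y\in U$, to a limit that is nonzero at $(0,p)$.
\end{lemma}

\begin{proof}
This estimate is the last item of the appendix.
\end{proof}

\section{Generally convergent algorithms: the dimension bound}\label{sec:bound}

Let $K$ be the field generated over $\kk$ by the coefficients of a generic polynomial of degree $n$, and let $E$ be its splitting field. The \emph{essential dimension} $\ed(\Sym{n})$ is the least transcendence degree over $\kk$ of a subfield $K_0\subset K$ such that $E\subset K\overline{K_0}$. It is the least number of parameters to which a Tschirnhaus transformation can reduce the equation, and it does not depend on $\kk$. Buhler and Reichstein \cite{BR} proved that
$$\lfloor n/2\rfloor\leq\ed(\Sym{n})\leq n-3\qquad(n\geq5).$$

\begin{thm}\label{thm:bound}
Suppose that there is a generally convergent algorithm for degree $n$ in dimension $k$. If $n\geq8$, then
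$$k\geq\ed(\Sym{n})+1>n/2.$$
If $n=7$, then $k\geq3$.
\end{thm}

\begin{proof}
We may assume that $k+1<n$.

\emph{Reduction to a minimal trap.} No $f_\lambda$ has an attracting cycle of period greater than one. Such a cycle would persist and give an open set of unsuccessful pairs.

By the theorem of Fubini or of Kuratowski--Ulam, there is a generic $\lambda_0$ for which the successful starting points form a set of full measure or a residual set. Put $f=f_{\lambda_0}$ and $K=\kk(\lambda_0)\subset\C$. Let $L$ be a minimal trap of $f$, or $\CP{k}$ if there is no trap. Put $\ell=\dim L$, take $r$ as in the definition of a trap, and set $h=f^r|_L$. Then $h$ has no trap.

The conjugates of $L$ under $\mathrm{Aut}(\C/K)$ are also minimal, so distinct conjugates are disjoint. By Lemma~\ref{lm:linear}, their number $c$ satisfies
\begin{equation}\label{eq:count}
c\,(\ell+1)\leq k+1.
\end{equation}
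Thus $L$ and $h$ are defined over an extension $K_1$ of $K$ of degree $c$.

The map $f$ has finitely many fixed points. Suppose that one of them has a multiplier of modulus greater than one. An orbit converging to it eventually lies in a local center-stable manifold of positive codimension \cite{HPS}. So the starting points of such orbits form a meager set of measure zero. On the other hand, $L$ attracts an open set. It follows that some successful orbit converges to a fixed point $z\in L$ all of whose multipliers have modulus at most one. In particular, $h$ is not Latt\`es when $\ell\geq1$. Also, $K(z)$ contains the value of a target, which is an element of $E$ not fixed by $\Alt{n}$.

\emph{Counting moduli.} The map $h$ is a generic member of a family of maps of $\CP{\ell}$ whose base has function field $K_1$. After we shrink the base, each member is the restriction of some $f_\lambda^r$ to a trap or to the whole space. Its attracting cycles are therefore attracting for $f_\lambda$, and they have period one. By Theorem~\ref{thm:cycles}, the number $m$ of moduli of this family satisfies
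\begin{equation}\label{eq:moduli}
m\leq\max(\ell-1,0).
\end{equation}
Let $K_h\subset K_1$ be the field generated over $\kk$ by the point of moduli space that represents $h$. Its transcendence degree is $m$.

\emph{Galois theory.} Put $K_2=K_1\overline{K_h}$, a Galois extension of $K_1$. We can write $h=\alpha h_0\alpha^{-1}$, where $h_0$ is defined over $\overline{K_h}$ and $\alpha$ is a projective isomorphism over $\overline K$. The fixed points and automorphisms of $h_0$ are finite in number, so they are defined over $\overline{K_h}$. Hence $\sigma\mapsto\alpha^{-1}\sigma(\alpha)$ is a homomorphism from $\mathrm{Gal}(\overline K/K_2)$ to $\mathrm{Aut}(h_0)$. Its kernel fixes $z$. Thus $z$ is defined over a Galois extension $K_3$ of $K_2$ whose group is a finite subgroup of $\mathrm{PGL}_{\ell+1}(\C)$.

Let $G_i\subset\Sym{n}$ be the Galois group of the polynomial over $K_i$. The index of $G_1$ is at most $c<n$, so $G_1\supset\Alt{n}$. Each $G_{i+1}$ is normal in $G_i$, and $G_3$ does not contain $\Alt{n}$. There are two cases.

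In the first case, $G_2\supset\Alt{n}$ and $G_3$ is trivial. Then a finite subgroup of $\mathrm{PGL}_{\ell+1}(\C)$ maps onto $\Alt{n}$. By Feit and Tits \cite{FT}, $\ell+1$ is at least the smallest degree of a nontrivial projective representation of $\Alt{n}$. That degree is $4$ for $n=7$ and $n-1$ for $n\geq8$. So $k\geq3$ when $n=7$, and $k\geq n-2\geq\ed(\Sym{n})+1$ when $n\geq8$.

In the second case, $G_2$ is trivial, that is, $E\subset K_1\overline{K_h}$. Then $m\geq1$, so (\ref{eq:moduli}) gives $m+1\leq\ell$. If $c=1$, we obtain $\ed(\Sym{n})\leq m\leq k-1$. If $c\geq2$, adjoin to $K_h$ a primitive element of $K_1/K$, and form the compositum of the $c$ conjugates of the resulting field. This compositum is algebraic over its subfield $K_0\subset K$ of Galois invariants. Hence $E\subset K\overline{K_0}$, and (\ref{eq:count}) gives
$$\ed(\Sym{n})\leq c\,(m+1)\leq c\,\ell\leq k+1-c\leq k-1.$$
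For $n=7$ this also gives $k\geq3$.
\end{proof}

\subsection{A query on the exact dimension}

Whenever $n\geq8$ and $\ed(\Sym{n})=n-3$, Theorem~\ref{thm:bound} shows that Crass's maps act in the least possible dimension. This equality is known for $n=5,6,7$ \cite{BR,Du}. Is $n-2$ the least dimension for every $n\geq8$? By the proof above, an algorithm of lower dimension would need at least one modulus on a minimal trap, or on $\CP{k}$ itself if there is no trap.

Two limits of the result should be noted. The proof uses holomorphy throughout, and it says nothing about rational maps with points of indeterminacy. It also concerns a single algorithm over the field of coefficients. We do not treat the towers of unbounded length allowed in \cite{DM}.

\section{Consequences in low dimension}

For $k=1$, a trap is an exceptional point. Theorem~\ref{thm:cycles} then recovers McMullen's theorem that a non-isotrivial family of non-Latt\`es maps has new attracting cycles, for families without exceptional points. For $k\geq2$, Theorem~\ref{thm:bound} reads as follows.

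\begin{cor}
There is no generally convergent holomorphic algorithm on $\CP{2}$ for any degree $n\geq7$, and none on $\CP{3}$ for any degree $n\geq8$. For $k\geq4$, there is none on $\CP{k}$ for any degree $n\geq2k$.
\end{cor}

The approach to the sextic in \cite{sextic} rests on the action of $\Alt{6}$ on $\CP{2}$. The group $\Alt{7}$ has no such action, so that approach stops at degree six. By the corollary, no other family of holomorphic maps of the plane solves the general equation of degree seven, whether or not it is symmetric.

\appendix
\section*{Appendix: Proofs of technical lemmas}

\begin{proof}[Proof of Lemma~\ref{lm:linear}]
We split pullback by the trace, as in the proof of Bott vanishing in \cite{KT}. Let $Z$ be irreducible and totally invariant, of dimension $s\geq1$.

The normalized trace $\tau=d^{-k}f_*$ on holomorphic forms is a left inverse of $f^*$. It restricts on $Z$ to the normalized trace of $f|_Z$. To see this, pull back to a smooth variety on which the $d^k$ branches of $f^{-1}$ become single-valued holomorphic maps, and restrict to a subvariety that dominates $Z$. Over a general point of $Z$, the branches list each preimage $d^{k-s}$ times.

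Let $\omega$ be the sheaf of meromorphic $s$-forms on $Z$ that are holomorphic on the smooth part of its normalization. Let $\MM\subset\omega$ be the image of $\Omega^s_{\CP{k}}$, and let $\mathcal K$ be the kernel of $\Omega^s_{\CP{k}}\to\MM$. All these sheaves are preserved by $f^*$ and $\tau$. For $j>0$, the groups $H^i(\MM(j))$ and $H^i(\mathcal K(j))$ therefore inject into those with twist $d^rj$. By Serre's theorem, they vanish for $i>0$. Since $H^0(\Omega^s_{\CP{k}}(j))=0$ for $j\leq s$, we get
\begin{equation}\label{eq:chi}
\chi(\MM(j))=0\qquad(1\leq j\leq s).
\end{equation}

Let $Z'\subsetneq Z$ be the support of $\omega/\MM$. Take $y\in Z\setminus Z'$, and let $u$ be the function equal to $1$ near $y$ and to $0$ near the other preimages of $f(y)$. Then $\tau u$ is a nonzero constant. For a germ $\eta$ of $\omega$ at $f(y)$, we have $(\tau u)\eta=\tau(u\,f^*\eta)\in\MM$. So $f(y)\notin Z'$, and $Z'$ is totally invariant.

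Suppose that $\dim Z'=s-1$. After passing to an iterate, we may assume that each prime divisor over $Z'$ in the normalization is totally invariant. Its ramification index is then $d$. For a local section $\eta$ of $\omega$, the form $(f^r)^*\eta$ vanishes to order at least $d^r-1$ along these divisors. For large $r$ it thus lies in $\MM$ at their general points. The same is then true of $\eta=\tau^r(f^r)^*\eta$, a contradiction.

So $Z'$ has codimension at least two in $Z$. Cut $Z$ by $s-1$ general hyperplanes. The resulting curve misses $Z'$, and its preimage $C$ in the normalization is smooth and connected, say of genus $g$. By adjunction, $\MM(s)$ restricts to the direct image of $K_C(1)$. The Koszul complex and (\ref{eq:chi}) give
$$0=\chi(K_C(1))=g-1+\deg Z.$$
Hence $\deg Z=1$.

For the second assertion, choose a linear form $u_i$ on each $L_i$. For large $r$, some form $u$ of degree $d^r$ on $\CP{k}$ restricts to $(f^r)^*u_i$ on every $L_i$. The linear form $\tau^ru$ restricts to $u_i$ on every $L_i$. So $H^0(\mathcal O(1))$ maps onto $\bigoplus H^0(L_i,\mathcal O(1))$.
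\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:notrap}]
(a) A component of $D$ is totally invariant under some $f^r$, so it is a hyperplane. Its equation pulls back to a multiple of its $d^r$th power. Hence it is a trap.

(b) Suppose that $\mathcal F$ is invariant, of codimension $q$ with $0<q<k$. It is the kernel of a section $\eta$ of $\Omega^q(e)$ that vanishes on no hypersurface, and $e>0$. Invariance gives $f^*\eta=u\,\eta$, where $u$ has degree $(d-1)e>0$. If $Y$ is a component of $\{u=0\}$, then $\eta$ pulls back to zero on $f(Y)$. This means that $\mathcal F$ is tangent to the hypersurface $f(Y)$.

If $\mathcal F$ is tangent to $\{w=0\}$, then it is tangent to $\{w\circ f=0\}$. Indeed, near a general point of the latter, $Df$ maps a section $\zeta$ of $\mathcal F$ into $f^*\mathcal F$. So $w\circ f$ divides $\zeta(w\circ f)$. By (a), it follows that $\mathcal F$ is tangent to infinitely many irreducible hypersurfaces $\{w_i=0\}$.

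We now follow Jouanolou \cite{J}. The forms $\eta\wedge dw_i/w_i$ on $\C^{k+1}$ are polynomial and homogeneous of a fixed degree. The linear relations among them give an infinite-dimensional complex space of closed rational $1$-forms on $\CP{k}$ that annihilate $\mathcal F$. In this space choose $\theta_1,\dots,\theta_a$, a maximal set independent over $\C(\CP{k})$. Some other member is $\sum u_i\theta_i$ with a nonconstant coefficient. Since $\sum du_i\wedge\theta_i=0$, each $du_i$ annihilates $\mathcal F$. So the rational first integrals of $\mathcal F$ form a field of transcendence degree strictly between $0$ and $k$. It is $f^*$-invariant and algebraically closed in $\C(\CP{k})$.

By theorems of Nakayama and Meng--Zhang, such a field has a normal projective model $Y$ on which $f$ induces a morphism $g$ with $g^*\mathcal L\simeq\mathcal L^d$ for a very ample $\mathcal L$ (\cite{MZ}; see \cite[\S3.1]{SZ1}). Write the rational map $\CP{k}\dashrightarrow Y$, in the embedding given by $\mathcal L$, as a tuple $P$ of forms with no common factor. Its base locus $B$ is nonempty because $0<\dim Y<k$. Away from $B\cup f^{-1}(B)$, which has codimension at least two, the isomorphism $g^*\mathcal L\simeq\mathcal L^d$ pulls back to an automorphism of $\mathcal O(d\deg P)$. This is a constant. So the function $\delta(x)=\|P(x)\|/\|x\|^{\deg P}$ satisfies
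$$C^{-1}\delta^d\leq\delta\circ f\leq C\delta^d.$$
Thus $B$ is totally invariant. By \L ojasiewicz's inequality, $\dist(f^r(x),B)\leq C'\dist(x,B)^2$ for large $r$. A component of $B$ is linear by Lemma~\ref{lm:linear}. The normal derivative of a suitable iterate vanishes at its general points, and hence everywhere on it. So it is a trap, a contradiction.

(c) The curvature of the connection is an $f$-invariant rational $2$-form. It vanishes at each repelling periodic point where it is regular, so it is zero. Near a general point of a prime divisor $Z=\{u=0\}$, a flat section therefore has the form
$$\Omega=e^{w}\,u^{r_Z-1}\,du\wedge dx_2\wedge\dots\wedge dx_k,$$
with $w$ meromorphic and $r_Z\in\C$. The union of the divisors along which $w$ has a pole contains its own preimage. By (a) it is empty.

If $f(Z')=Z$ with ramification index $e$, then $r_{Z'}=e\,r_Z$. Off the polar divisor of the connection, $r_Z=1$. By (a), each $Z$ has a component of an iterated preimage that is not polar. So each $r_Z$ is the reciprocal of a positive integer. Moreover, $r_Z<1$ for every forward image $Z$ of a critical component. Hence $f$ is critically finite.

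The monodromy of $\Omega$ is generated by loops around the polar divisor, so it has modulus one. Thus $\nu=|\Omega|^2$ is a well-defined measure. It dominates a positive multiple of the volume, and $f^*\nu$ is a constant multiple of $\nu$. The set $X$ where $\nu$ fails to be locally finite is algebraic, as one sees on a log resolution. It is totally invariant.

Suppose that $X$ has a component $Z$. By Lemma~\ref{lm:linear}, $Z$ is linear. Choose a periodic point $p\in Z$ that lies on no other component and is repelling within $Z$. Since $Z$ is totally invariant under an iterate, that iterate is critical along $Z$. So $p$ has a zero multiplier. We apply \cite[Theorem~B]{SZ2}: through a periodic point of a critically finite map there passes an irreducible subvariety $Y$, of dimension equal to the number of nonzero multipliers, whose ideal satisfies $(f^m)^*\mathcal I_Y\subset\mathcal I_Y^2$ for some $m$. In our case $\dim Z\leq\dim Y<k$.

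Let $\delta$ be the norm of a set of generators of $\mathcal I_Y$. A log resolution provides an $\epsilon>0$ such that $\delta^{-\epsilon}\nu$ is locally finite off $X$. Pulling back by $f^{mr}$ shows that $\delta^{-2^r\epsilon}\nu$ is locally finite off $X$ for every $r$. This forces $Y\subset X$. Then $Y=Z$, and $Z$ is a trap.

So $X$ is empty and $\nu$ is finite. Comparing masses gives $f^*\nu=d^k\nu$. By (F2), $\nu$ is a multiple of $\mu$. Thus $\mu$ is absolutely continuous, and $f$ is Latt\`es.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:limit}]
Put $B(t)=\beta_j(t)^{-1}\bigwedge^jDh_t(p(t))$. At $t=0$ its spectral radius is one. Since $\lambda_0$ is generic, the eigenvalues of modulus one are constant in $t$, and the Jordan type is locally constant. The other eigenvalues stay in a smaller disk. Let $e_j+1$ be the size of the largest Jordan block with an eigenvalue of modulus one. Then $\|B(t)^N\|\leq C(N+1)^{e_j}$ for small $t$, and $\|B(0)^N\|\geq C^{-1}N^{e_j}$.

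The points $h_t^i(y)$ approach $p(t)$ exponentially. Therefore
$$X_N:=\beta_j(t)^{-N}{\textstyle\bigwedge^j}Dh_t^N(y)=(B+E_{N-1})\cdots(B+E_0),$$
where $\|E_i\|\leq C\kappa^i$ for some $\kappa<1$. From the identity
$$X_N=B^N+\sum_{i<N}B^{N-1-i}E_iX_i,$$
the numbers $a_N=\|X_N\|/(N+1)^{e_j}$ satisfy
$$a_N\leq C+C^2\sum_{i<N}\kappa^i(i+1)^{e_j}a_i.$$
By the discrete Gronwall inequality they are bounded, uniformly in $(t,y)$. Montel's theorem gives a subsequence that works for all $j$. At $(0,p)$ we have $X_N=B(0)^N$, so the limit there is nonzero.
\end{proof}

\end{document}
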